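\documentclass[preprint,3p,12pt,authoryear]{elsarticle}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{framed}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\re}{r.e.\ }
\newcommand{\Rt}{\mathcal{R}_{\mathrm{T}}}
\newcommand{\leqt}{\leq_{\mathrm{T}}}
\newcommand{\nleqt}{\nleq_{\mathrm{T}}}
\newcommand{\fin}{\texttt{fin}}
\newcommand{\bm}[1]{\mathbf{#1}}
\newcommand{\rs}{\restriction}

\begin{document}

\begin{frontmatter}

\title{Fickleness and the biinterpretability of the\\ recursively enumerable Turing degrees with arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the recursively enumerable (r.e.) Turing degrees $\Rt$ are biinterpretable with first-order arithmetic using parameters. That is, finitely many degrees define a copy of $\langle\omega,+,\times\rangle$ together with the map that sends $e$ to the degree of the $e$-th \re set. This proves the biinterpretability conjecture for $\Rt$ in its form with parameters. It follows that $\Rt$ has a finite automorphism base, has at most countably many automorphisms, and is a prime model. A relation on $\Rt$ is definable without parameters if and only if it is arithmetical and invariant under automorphisms. Nies had shown that the arithmetical relations above a fixed nonzero degree are definable with parameters. We pass from two such cones to the whole structure by testing which joins of a degree are ``$>\omega$-fickle'', a property that can be read off from the ordering. We do not decide whether $\Rt$ is rigid.
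\end{abstract}

\begin{keyword}
recursively enumerable \sep Turing degrees \sep fickleness \sep definability \sep biinterpretability \sep automorphism
\MSC 03D25 \sep 03D35 \sep 03D55
\end{keyword}

\end{frontmatter}

\section{Introduction}
A central problem about the recursively enumerable (r.e.) Turing degrees $\langle\Rt,\leq\rangle$ is to determine which properties of \re sets can be recognized from the ordering alone. The problem has been approached from two sides.

The first approach looks for a small configuration that appears below exactly the degrees with a given property. It has worked well for \emph{fickleness}, which measures how often approximations to the functions computed by a degree must change their minds. The degrees that bound a critical triple are the $>\omega$-fickle ones \citep{dgw}, and the lattice $M_3$ marks the level $\omega^\omega$ \citep{dg}. \citet{ko}, whose terminology we use, found further lattices for the level $\omega^\omega$ and searched for one that recognizes $>\omega^2$-fickleness. Each characterization of this kind makes one more class of degrees first-order definable.

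The second approach aims at all classes at once. Since $\leqt$ is an arithmetical relation on indices, every relation that is definable in $\Rt$ is arithmetical. The \emph{biinterpretability conjecture} of Harrington and of Slaman and Woodin asserts the converse; see \citet{nss}. It has a form without parameters, which implies that $\Rt$ is rigid, and a form with parameters, which is the one studied by \citet{nies}. Two main partial results are known. \citet{nss} defined, without parameters, all arithmetical relations that are invariant under the double jump. \citet{nies} defined, with parameters, all arithmetical relations on a cone $[\bm{d},\bm{0}']$ with $\bm{d}>\bm{0}$.

More is known for larger structures. Biinterpretability with parameters was proved for all the Turing degrees by \citet{sw}, and for the degrees below $\bm{0}'$ by \citet{ss}. The full Turing degrees have recently been shown to be rigid \citep{openai}. These results use degrees that are not r.e., and automorphisms of $\Rt$ are not known to extend to the larger structures. To our knowledge it has remained open even whether $\Rt$ has only countably many automorphisms.

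We combine the two approaches to prove the conjecture with parameters. Let $\bm{w}_e$ be the degree of the $e$-th \re set $W_e$.

\begin{Theorem} \label{thm:main}
There is a finite tuple $\bar{\bm{q}}$ of \re degrees from which the following are first-order definable in $\langle\Rt,\leq\rangle$:
\begin{enumerate}
\item a set $N=\{\hat0,\hat1,\hat2,\ldots\}$ of distinct degrees;
\item the operations $(\hat m,\hat n)\mapsto\widehat{m+n}$ and $(\hat m,\hat n)\mapsto\widehat{mn}$ on $N$;
\item the map $\hat e\mapsto\bm{w}_e$ from $N$ onto $\Rt$.
\end{enumerate}
\end{Theorem}

\begin{Corollary} \label{cor:param}
\leavevmode
\begin{enumerate}
\item A relation on $\Rt$ is definable with parameters if and only if it is arithmetical. For all $k,r\geq1$, a single formula defines every $r$-ary $\Sigma^0_k$ relation as its parameters vary.
\item $\Rt$ has a finite automorphism base. It has at most countably many automorphisms, and each of them is arithmetical.
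\end{enumerate}
\end{Corollary}

\begin{Corollary} \label{cor:free}
\leavevmode
\begin{enumerate}
\item A relation on $\Rt$ is definable without parameters if and only if it is arithmetical and invariant under all automorphisms of $\Rt$.
\item $\Rt$ is a prime model of its theory, and has no proper elementary substructure.
\item $\Rt$ is rigid if and only if every arithmetical relation on $\Rt$ is definable without parameters.
\end{enumerate}
\end{Corollary}

In particular, every level of the fickleness hierarchy is definable with parameters, and a level is definable outright as soon as it is invariant.

To prove Theorem~\ref{thm:main} we must get below the cones in Nies's theorem. Joining with a fixed $\bm{d}>\bm{0}$ loses information, since many degrees $\bm{x}$ have the same join $\bm{x}\cup\bm{d}$. We instead join $\bm{x}$ with each member of a sequence $\langle\bm{p}_n\rangle$, and ask only whether $\bm{x}\cup\bm{p}_n$ is $>\omega$-fickle. We build the sequence so that the answers determine $\bm{x}$, and so that each $\bm{p}_n$ is the meet of two degrees taken from two fixed cones. Nies's theorem then makes the sequence definable.

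The idea of detecting a degree through its joins goes back to work on the jump by \citet{ls}, \citet{cgs} and \citet{jly}. Extending a definable indexing from part of a structure to all of it is also the plan of \citet{ss}, and our corollaries parallel theirs for the degrees below $\bm{0}'$. The new ingredient is Theorem~\ref{thm:join}.

In Section~\ref{sec:low} we find a sequence of very low degrees that separates the \re degrees. In Section~\ref{sec:join} we construct the $\bm{p}_n$. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:param} in Section~\ref{sec:index}, and Corollary~\ref{cor:free} in Section~\ref{sec:free}. Section~\ref{sec:future} lists some questions.

\subsection{Defining Fickleness and Arithmetical Relations}
We need only the first non-trivial level of the hierarchy of \citet{dg}. As in \citet{dgw}, we quantify over functions.

\begin{Definition}
A function $f:\omega\to\omega$ is \emph{$\omega$-computably approximable} ($\omega$-c.a.) if there are computable functions $a(x,s)$ and $h(x)$ such that $f(x)=\lim_s a(x,s)$, and $a(x,s+1)\neq a(x,s)$ for at most $h(x)$ many $s$. A degree is \emph{$\leq\omega$-fickle}, or \emph{totally $\omega$-c.a.}, if every function it computes is $\omega$-c.a. Otherwise it is \emph{$>\omega$-fickle}.
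\end{Definition}

Three incomparable \re degrees $\bm{a}_0,\bm{a}_1,\bm{b}$ form a \emph{critical triple} if $\bm{a}_0\cup\bm{b}=\bm{a}_1\cup\bm{b}$, and every \re degree below both $\bm{a}_0$ and $\bm{a}_1$ is below $\bm{b}$.

\begin{Theorem}[\citealp{dgw}] \label{thm:dgw}
An \re degree is $>\omega$-fickle if and only if it bounds a critical triple. In particular, the $\leq\omega$-fickle degrees are definable in $\Rt$.
\end{Theorem}

\begin{Definition}
A relation $S\subseteq\Rt^r$ is $\Sigma^0_k$ if $\{(e_1,\ldots,e_r):(\bm{w}_{e_1},\ldots,\bm{w}_{e_r})\in S\}$ is $\Sigma^0_k$. It is \emph{arithmetical} if it is $\Sigma^0_k$ for some $k$.
\end{Definition}

\citet{nies} proved that for each $k\geq7$, the $\Sigma^0_k$ relations that are bounded from below by a nonzero degree are uniformly definable from parameters. We do not need the uniformity.

\begin{Theorem}[\citealp{nies}] \label{thm:nies}
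Let $\bm{d}>\bm{0}$ be an \re degree. Every arithmetical relation $S\subseteq[\bm{d},\bm{0}']^r$ is definable in $\Rt$ with parameters.
\end{Theorem}

Besides these two theorems, we use the density of $\Rt$ \citep{sacks64} and the non-diamond theorem, which says that two nonzero \re degrees with meet $\bm{0}$ do not join to $\bm{0}'$ \citep{lachlan}.

Our notation follows \citet{soare}. A computation $\Phi(A\oplus B;m)$ with use $u$ depends only on $A\rs u$ and $B\rs u$, and uses at stage $s$ are at most $s$. A computation is \emph{injured} when a number below its use enters the oracle. A number is \emph{large} if it exceeds the current stage and all numbers mentioned so far. We write $\sigma\prec Y$ if the string $\sigma$ is an initial segment of $Y$.

\section{Some Low Degrees that Separate the R.E.\ Degrees} \label{sec:low}
A uniformly \re sequence $\langle Y_n\rangle$ is \emph{uniformly low} if there is a computable $g$ with $Y_n'(k)=\lim_s g(n,k,s)$ for all $n,k$. This holds if each computation $\Phi_k(Y_n;k)[s]$ is injured only finitely often. We begin with the splitting theorem of \citet{sacks63}, recalling the proof to show that it is uniform.

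\begin{Lemma} \label{lemma:split}
There is a uniformly low sequence $\langle L_b\rangle$ with $W_e\equiv_{\mathrm{T}}L_{2e}\oplus L_{2e+1}$ for all $e$.
\end{Lemma}
\begin{proof}
Enumerate $W_e$ one element at a time. When $x$ enters $W_e$, find the least $\langle k,i\rangle$ with $i<2$ such that $\Phi_k(L_{2e+i};k)$ currently converges with use $>x$, and put $x$ into $L_{2e+1-i}$. If there is no such pair, put $x$ into $L_{2e}$. The computation for $\langle k,i\rangle$ can be injured only by a number below the use for a smaller pair. By induction those uses are bounded, so it is injured finitely often.
\end{proof}

We exploit lowness through the guessing method of \citet{robinson}, in the following form. If $\langle Y_n\rangle$ is uniformly low, a construction may use infinitely many \emph{tests} for each $Y_n$. At stage $s$ it may \emph{submit} a string $\sigma\prec Y_{n,s}$ to a test, which at once \emph{accepts} or \emph{rejects} it. Call $\sigma$ \emph{true} if $\sigma\prec Y_n$.

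\begin{Lemma} \label{lemma:test}
The tests can be implemented so that:
\begin{enumerate}
\item a true string is always accepted;
\item if no true string is ever submitted to a test, then that test accepts at only finitely many stages.
\end{enumerate}
\end{Lemma}
\begin{proof}
The strings submitted to a given test form an \re set. By the recursion theorem, the construction can compute for each test a number $k$ such that $k\in Y_n'$ if and only if a true string is ever submitted to it. After submitting $\sigma$ at stage $s$, search for the least $t\geq s$ such that $\sigma\not\prec Y_{n,t}$ or $g(n,k,t)=1$. Reject in the first case, and accept otherwise. If $\sigma$ is not true, the first case eventually holds. If $\sigma$ is true, the first case never holds and the second eventually does. So the search ends, and (1) holds. Under the hypothesis of (2), $g(n,k,t)=0$ for almost all $t$.
\end{proof}

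\begin{Definition}
An enumeration of a set $Y$ is \emph{steady} if, for every $k$, the computation $\Phi_k(Y;k)[s]$ is injured at most $k^2$ times.
\end{Definition}

A uniformly given sequence of steady enumerations is uniformly low. Steadiness is a strong form of superlowness, and gives us the following.

\begin{Lemma} \label{lemma:steady}
Suppose $Y$ has a steady enumeration and $\psi$ is partial computable in $Y$. Then there are computable functions $\tilde\psi(x,s)$ and $c(x)$ such that $\tilde\psi(x,-)$ changes at most $c(x)$ times, and $\lim_s\tilde\psi(x,s)=\psi(x)$ whenever $\psi(x)$ is defined.
\end{Lemma}
\begin{proof}
Take a computable $p$ with $\psi(x)\simeq\Phi_{p(x)}(Y;p(x))$. Let $\tilde\psi(x,s)$ be the latest value of this computation seen by stage $s$, or $0$ if there is none. Let $c(x)=p(x)^2+1$.
\end{proof}

Steady sets are enough to witness every non-reduction to an $L_b$.

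\begin{Lemma} \label{lemma:witness}
There is a uniformly given sequence of steady enumerations of sets $\langle G_j\rangle$ such that, whenever $W_a\nleqt L_b$, there is a $j$ with $G_j\leqt W_a$ and $G_j\nleqt L_b$.
\end{Lemma}
\begin{proof}
We build $G=G_{\langle a,b\rangle}$ uniformly from $X=W_a$ and $Y=L_b$, with requirements
\[R_e:\quad G\neq\Phi_e(Y).\]
Each $R_e$ has a test for $Y$, and enumerates only numbers from the column $\omega^{[e]}$. Let $c_e$ be the number of elements it has enumerated so far. Say $R_e$ is \emph{quiet} if its test has accepted a string, and the last such string is still an initial segment of the current $Y$.

At stage $s+1$, consider each $e\leq s$ such that $R_e$ is not quiet. A number $z\leq s$ in $\omega^{[e]}\setminus G$ is \emph{eligible} if
\begin{itemize}
\item $X_{s+1}\rs z\neq X_s\rs z$;
\item $\Phi_e(Y;z)[s+1]=0$, say with use $u_z$;
\item $z$ is at least the use of every convergent $\Phi_k(G;k)[s]$ with $k\leq e+c_e$.
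\end{itemize}
Submit the strings $Y_{s+1}\rs u_z$ for eligible $z$, one at a time. At the first acceptance, enumerate the corresponding $z$ into $G$ and pass to the next $e$.

By permitting, $G\leqt X$. The requirement $R_e$ can injure $\Phi_k(G;k)$ only while $e+c_e<k$. So only the $R_e$ with $e<k$ can injure it, each at most $k$ times, and the enumeration is steady.

Suppose $\Phi_e(Y)=G$. We show that $X\leqt Y$. No true string is submitted by $R_e$, since it would be accepted and would create a permanent disagreement. By Lemma~\ref{lemma:test}, there is a stage $s_0>e$ after which the test never accepts and $R_e$ is never quiet. Then $c_e$ is constant after $s_0$, and $G\cap\omega^{[e]}$ is finite. Let $r$ bound this finite set and all uses of $\Phi_k(G;k)[s]$ for $k\leq e+c_e$ and $s\in\omega$.

Given $z>r$ in $\omega^{[e]}$, use $Y$ to find a stage $s>\max(s_0,z)$ at which $\Phi_e(Y;z)[s]=0$ by a $Y$-correct computation. If $X\rs z$ changed after stage $s$, then $z$ would be eligible and a true string would be submitted. So $X\rs z=X_s\rs z$.
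\end{proof}

\section{Some Joins where One Permission Gives $>\omega$-Fickleness} \label{sec:join}
\begin{Theorem} \label{thm:join}
Let $\langle X_n\rangle$ be uniformly r.e., and let $\langle Y_n\rangle$ be given by a uniform sequence of steady enumerations. There are noncomputable \re sets $D_0,D_1$ and a uniformly \re sequence $\langle P_n\rangle$ such that for all $n$:
\begin{enumerate}
\item every function computable in both $P_n\oplus D_0$ and $P_n\oplus D_1$ is computable in $P_n$;
\item $Y_n\oplus P_n$ has $\leq\omega$-fickle degree;
\item if $X_n\nleqt Y_n$, then $X_n\oplus P_n$ has $>\omega$-fickle degree;
\item if $X_n=\emptyset$, then $P_n=\emptyset$.
\end{enumerate}
\end{Theorem}

For example, taking $Y_n=\emptyset$ shows that every nonzero \re degree joins some degree that bounds no critical triple to one that does. What matters for us is that a single pair $D_0,D_1$ works for all $n$.

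The rest of this section proves the theorem. We build functions $f_n\leqt X_n\oplus P_n$. Let $\langle a_e,h_e\rangle_e$ list all pairs consisting of a primitive recursive function $a_e(z,s)$ and a partial computable function $h_e(z)$. Say that $\langle a_e,h_e\rangle$ \emph{approximates} $f$ if $h_e$ is total and, for all $z$, $a_e(z,-)$ changes at most $h_e(z)$ times and has limit $f(z)$. By slowing down approximations, every $\omega$-c.a.\ function is approximated by one of these pairs. The requirements are:
\begin{align*}
\delta_{i,e}:\;\; &D_i\neq\varphi_e\qquad(i<2),\\
\eta_{n,e_0,e_1}:\;\; &\Phi_{e_0}(P_n\oplus D_0)=\Phi_{e_1}(P_n\oplus D_1)=H\text{ is total}\implies H\leqt P_n,\\
\tau_{n,e}:\;\; &\Phi_e(Y_n\oplus P_n)\text{ is total}\implies\Phi_e(Y_n\oplus P_n)\text{ is $\omega$-c.a.},\\
\rho_{n,e}:\;\; &X_n\nleqt Y_n\implies\langle a_e,h_e\rangle\text{ does not approximate }f_n.
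\end{align*}

Consider first how $\rho$ interacts with $\tau$, dropping the subscripts. To defeat $\langle a,h\rangle$, we pick an \emph{argument} $z$ and wait for $h(z)$ to converge. We then change $f(z)$ more than $h(z)$ times, each time after $a$ has caught up. We call this an \emph{attack} on $z$. Each change is recorded by enumerating a \emph{marker} into $P$. The markers may injure computations $\Phi(Y\oplus P;m)$, for which $\tau$ has to bound the number of changes. If $\tau$ first considers $m$ after $h(z)$ is known, it can allow for the attack in its bound. For the earlier $m$ it is too late, so the markers must lie above their uses.

This is where $X$ is used. We choose no marker until $X$ changes below $z$. That change tells $X\oplus P$ that an attack may be starting, so the first marker can be as large as we like. One permission from $X$ thus pays for all the changes of $f(z)$. If $Y$ later injures one of the earlier computations, that computation may return with a use above the marker, and we must give up the attack. We therefore need an $X$-change that comes after $Y$ has settled on these uses. If no argument receives one, then $X\leqt Y$.

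In that case $\rho$ appoints infinitely many arguments, and we cannot tell for which $n$ this happens. But a waiting argument has no marker. It therefore does not threaten the meet requirements $\eta$, and it need not be cancelled when lower priority requirements enumerate into $D_0$ or $D_1$. The tests for $Y$ ensure that $\rho$ opens only finitely many attacks. From the point of view of $\eta$, then, $\rho$ is a finitary requirement.

We use the tree $\{\infty,\fin\}^{<\omega}$, with $\infty$ to the left of $\fin$, and assign one requirement to each level. A node $\beta$ has \emph{lower priority} than $\alpha$ if it properly extends $\alpha$ or lies to the right of $\alpha$. When a node \emph{acts}, all nodes of lower priority are initialized. A $\rho$-node for $n$ is \emph{idle} if it extends $\rho'^\frown\infty$ for some other $\rho$-node $\rho'$ for the same $n$. An idle node does nothing and always has outcome $\fin$. In the strategies below, $s$ is the current stage.

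\begin{framed}
\noindent\textbf{$\delta_{i,e}$-strategy}: \emph{Initialize} $\delta$ by cancelling its follower. When $\delta$ is visited:
\begin{enumerate}
\item If $\delta$ has no follower, appoint a large follower and act.
\item If $\delta$ has a follower $y\notin D_i$ and $\varphi_e(y)[s]=0$, enumerate $y$ into $D_i$ and act.
\item Otherwise, the outcome is $\fin$.
\end{enumerate}
\end{framed}

\begin{framed}
\noindent\textbf{$\eta_{n,e_0,e_1}$-strategy}: The \emph{length} of $\eta$ is the largest $l\leq s$ such that the two \emph{sides} $\Phi_{e_0}(P_n\oplus D_0;m)$ and $\Phi_{e_1}(P_n\oplus D_1;m)$ converge and agree for all $m<l$. When $\eta$ is visited, the outcome is $\infty$ if the length is greater than at all earlier visits, and $\fin$ otherwise.
\end{framed}

The node $\tau$ believes a computation only after a test has accepted it. We then call the computation \emph{certified}, and it stays certified until $Y_n$ or $P_n$ changes below its use. If a certified computation at $m$ is lost through a change in $P_n$, we say that $m$ is \emph{hit} for $\tau$. Let $k(\tau)$ be the number of earlier stages, since $\tau$ was last initialized, at which $\tau$ had outcome $\infty$.

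\begin{framed}
\noindent\textbf{$\tau_{n,e}$-strategy}: \emph{Initialize} $\tau$ by discarding its certifications and giving each $m$ a new test for $Y_n$. Also give $m$ a new test whenever $m$ is hit. When $\tau$ is visited:
\begin{enumerate}
\item \emph{Certify}: For each $m\leq k(\tau)$ such that $\Phi_e(Y_n\oplus P_n;m)$ converges, say with use $u$, and is not certified, submit $Y_{n,s}\rs u$ to the test of $m$. If it is accepted, certify the computation and initialize all nodes to the right of $\tau^\frown\infty$.
\item \emph{Outcome}: The outcome is $\infty$ if every $m\leq k(\tau)$ now has a certified computation, and $\fin$ otherwise.
\end{enumerate}
\end{framed}

A $\rho$-node that is not idle keeps a finite list of arguments. Some of them are \emph{armed}, and an armed argument $z$ carries a string $\sigma(z)$. The node has at most one attack at a time, and the attack is on an armed argument. We define $f_n(z)$ to be the total number of \emph{steps} made in attacks on $z$ by nodes for $n$. Its current value is the number of such steps made so far.

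\begin{framed}
\noindent\textbf{$\rho_{n,e}$-strategy}: \emph{Initialize} $\rho$ by cancelling its arguments, attack and marker, and giving it a new test for $Y_n$.

When $\rho$ is visited, follow the first case that applies.
\begin{enumerate}
\item \emph{Step}: $\rho$ has an attack on $z$ with a marker $p$, and $a_e(z,s)$ equals the current value of $f_n(z)$. Enumerate $p$ into $P_n$. This is a step of the attack. If the attack has now made $h_e(z)+2$ steps, it continues without a marker. Otherwise choose a new large marker. In either case, act.
\item \emph{Wait}: $\rho$ has an attack, or $\rho$ has an argument $z$ for which $h_e(z)[s]$ diverges. The outcome is $\fin$.
\item \emph{Arm}: Otherwise, arm each unarmed argument $z$ as follows. If $z$ has never been armed, permanently set
\[Q(z)=\{(\tau,m):\tau\text{ is a $\tau$-node for }n,\ \ \tau^\frown\infty\preceq\rho,\ \ m\leq k(\tau)\}.\]
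Every pair in $Q(z)$ currently has a certified computation. Let $u$ be the largest of their uses, or $0$ if there are none, and set $\sigma(z)=Y_{n,s}\rs u$. Then appoint a new large argument, which is unarmed. The outcome is $\infty$. This case does not count as acting.
\end{enumerate}
At every stage, whether or not $\rho$ is visited, it also does the following.
\begin{enumerate}
\setcounter{enumi}{3}
\item \emph{Disarm}: For each armed $z$ with $\sigma(z)\not\prec Y_{n,s}$, disarm $z$. If there is an attack on $z$, end it and cancel its marker.
\item \emph{Permit}: If $\rho$ has no attack, go through the armed $z$ with $X_{n,s}\rs z\neq X_{n,s-1}\rs z$, submitting $\sigma(z)$ to the test of $\rho$. At the first acceptance, stop, \emph{open} an attack on $z$ with a large marker, and act.
\end{enumerate}
\end{framed}

An attack ends only through disarming or initialization, even if it has made all its steps.

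\begin{framed}
\noindent\textbf{Construction.} \emph{Stage $0$}: Initialize all nodes.

\emph{Stage $s>0$}: Update the sets $X_n$ and $Y_n$. Carry out \emph{Disarm} for all $\rho$-nodes. Then carry out \emph{Permit} for the finitely many $\rho$-nodes that have arguments, in order of priority.

Next, walk along the tree, starting by visiting the root. If the visited node acts, end the stage. Otherwise the visited node $\alpha$ has an outcome $o$. Initialize all nodes to the right of $\alpha^\frown o$, and visit $\alpha^\frown o$. End the stage after at most $s$ visits.
\end{framed}

Whenever a node is initialized, so are all its extensions. At most one number is enumerated into our sets at each stage, and it is enumerated by a visited node. We first prove three lemmas that do not mention the true path.

\begin{Lemma} \label{lemma:f}
At most $z$ attacks are opened on an argument $z$ of a node for $\rho_{n,e}$, and each makes at most $h_e(z)+2$ steps. The function $f_n$ is total, and $f_n\leqt X_n\oplus P_n$.
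\end{Lemma}
\begin{proof}
Arguments are chosen large, so $z$ is appointed at most once. Each attack on $z$ is opened when a number below $z$ enters $X_n$. This gives the bounds, and shows that $f_n$ is total.

To compute $f_n(z)$, use $X_n$ to find a stage after which $X_n\rs z$ does not change. No attack on $z$ is opened later. If an attack on $z$ currently has a marker, ask whether that marker is in $P_n$. If it is, wait for it to be enumerated, and repeat with the next marker. After finitely many rounds there is no marker, or the marker is not in $P_n$. Then $f_n(z)$ has its final value.
\end{proof}

\begin{Lemma} \label{lemma:protect}
Suppose a node $\rho$ for $n$ arms $z$. Until $z$ is disarmed or cancelled, no number below $|\sigma(z)|$ enters $P_n$, and the computations for the pairs in $Q(z)$ stay certified.
\end{Lemma}
\begin{proof}
When $z$ is armed, $\rho$ has no attack, and the nodes to the right of $\rho^\frown\infty$ are initialized. The $\rho$-nodes for $n$ that extend $\rho^\frown\infty$ are idle. So every remaining marker for $P_n$ belongs to a node of higher priority than $\rho$, and a step by such a node cancels $z$. Markers chosen later are large. This proves the first claim.

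For the second, a change in $Y_n$ below $|\sigma(z)|$ disarms $z$, and the initialization of a node $\tau\prec\rho$ cancels $z$.
\end{proof}

\begin{Lemma} \label{lemma:hits}
Suppose a node $\tau$ is initialized finitely often, and consider the construction after its last initialization. There is a function $K$ such that each $m$ is hit at most $K(m)$ times, and $K$ is computable if $\tau$ has outcome $\infty$ infinitely often. Moreover, for each $m$, computations at $m$ are certified only finitely often.
\end{Lemma}
\begin{proof}
Suppose $m$ is hit by a step of $\rho$, in an attack on $z$. The node $\rho$ does not have higher priority than $\tau$, since the step would initialize $\tau$. Nor does it lie to the right of $\tau^\frown\infty$. Such nodes were initialized when the computation was certified, so their markers exceed its use. Hence $\tau^\frown\infty\preceq\rho$. Since $z$ is armed, Lemma~\ref{lemma:protect} gives $(\tau,m)\notin Q(z)$.

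It follows that $z$ was first armed at a stage when $\tau$ had outcome $\infty$ and $k(\tau)<m$. There are at most $m$ such stages. Let $K(m)$ be the sum of $z\cdot(h(z)+2)$ over the finitely many $z$ armed at these stages, where $h$ is the bound function of the node that owns $z$. Each $h(z)$ has converged by the time $z$ is armed. By Lemma~\ref{lemma:f}, $m$ is hit at most $K(m)$ times. If $\tau$ has outcome $\infty$ infinitely often, we compute $K(m)$ by running the construction until $k(\tau)=m$.

So $m$ has a final test. If a true string is submitted to it, the resulting certified computation is never lost. Otherwise the test accepts finitely often. In both cases there are finitely many certifications at $m$.
\end{proof}

The \emph{true outcome} of a node is the leftmost outcome that it has infinitely often. The \emph{true path} starts at the root and follows true outcomes.

\begin{Lemma} \label{lemma:path}
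Each node $\alpha$ on the true path is visited infinitely often, is initialized finitely often, acts finitely often, and has a true outcome.
\end{Lemma}
\begin{proof}
Assume the lemma for the nodes $\beta\prec\alpha$. Then $\alpha$ is visited infinitely often, and there are only finitely many visits to nodes to the left of $\alpha$. Those nodes appoint finitely many arguments, so by Lemma~\ref{lemma:f} they open finitely many attacks. Hence the nodes of higher priority than $\alpha$ act finitely often in total.

The only other way for $\alpha$ to be initialized infinitely often is through certifications by a node $\tau$ with $\tau^\frown\fin\preceq\alpha$. For such a node $k(\tau)$ is eventually constant, so Lemma~\ref{lemma:hits} shows that it certifies finitely often. Thus $\alpha$ has a last initialization.

After that, a $\delta$-node acts at most twice. Suppose $\alpha$ is a $\rho$-node. If a true string is submitted to its final test, the attack that is opened never ends, and no further attack is opened. Otherwise the test accepts finitely often. In both cases $\alpha$ opens finitely many attacks, and so acts finitely often. The other nodes never act. Therefore $\alpha$ has an outcome at almost every visit, and has a true outcome.
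\end{proof}

It follows as usual that every $\delta$-requirement is met, so $D_0$ and $D_1$ are noncomputable. In the next three lemmas we work after the last initialization of the node in question. From then on, no node of higher priority acts.

\begin{Lemma} \label{lemma:tau}
Let $\tau$ be the node for $\tau_{n,e}$ on the true path. If its true outcome is $\infty$, then every $m$ eventually has a permanently certified computation. The requirement $\tau_{n,e}$ is met.
\end{Lemma}
\begin{proof}
If the true outcome is $\infty$, then $m$ has a certified computation at infinitely many stages. By Lemma~\ref{lemma:hits}, one of these computations is permanent.

Now suppose $\Phi_e(Y_n\oplus P_n)$ is total. If $k(\tau)$ were eventually constant, the correct computations at all $m\leq k(\tau)$ would eventually be certified, by Lemma~\ref{lemma:test}(1). Then $\tau$ would have outcome $\infty$ again, a contradiction. So the true outcome is $\infty$, and the function $K$ of Lemma~\ref{lemma:hits} is computable.

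Let $i(m,s)\leq K(m)$ be the number of times that $m$ has been hit by stage $s$. Let $\psi(m,i)$ be the value of the first $Y_n$-correct computation that is certified at $m$ when $m$ has been hit exactly $i$ times. Then $\psi$ is partial computable in $Y_n$. For $i=\lim_s i(m,s)$, such a computation exists and is permanent, so $\psi(m,i)=\Phi_e(Y_n\oplus P_n;m)$.

Take $\tilde\psi$ and $c$ from Lemma~\ref{lemma:steady}. The computable function $\tilde\psi(m,i(m,s),s)$ converges to $\Phi_e(Y_n\oplus P_n;m)$, and changes at most
\[K(m)+\sum_{i\leq K(m)}c(m,i)\]
times.
\end{proof}

\begin{Lemma} \label{lemma:rho}
Let $\rho$ be a node for $\rho_{n,e}$ on the true path that is not idle. If its true outcome is $\infty$, then $X_n\leqt Y_n$. If its true outcome is $\fin$, then $\langle a_e,h_e\rangle$ does not approximate $f_n$.
\end{Lemma}
\begin{proof}
Suppose the true outcome is $\infty$. Then $\rho$ appoints infinitely many arguments, and no attack of $\rho$ lasts forever. So no true string is submitted to its test. Fix a stage $s_0$ after which the test never accepts and $\rho$ has no attack.

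Let $z$ be an argument. The nodes $\tau$ occurring in $Q(z)$ have true outcome $\infty$. By Lemma~\ref{lemma:tau}, the finitely many computations for $Q(z)$ eventually become permanent. Since $z$ is rearmed whenever necessary at stages with outcome $\infty$, it is eventually armed with a true string. Using $Y_n$, find a stage $s>s_0$ at which $z$ is armed and $\sigma(z)$ is true. Then $z$ is never disarmed. A later change in $X_n\rs z$ would cause $\sigma(z)$ to be submitted, which is impossible. So $X_n\rs z=X_{n,s}\rs z$, and hence $X_n\leqt Y_n$.

Suppose the true outcome is $\fin$. Then $\rho$ has finitely many arguments and opens finitely many attacks. If eventually there is no attack, then $h_e$ diverges on one of the arguments. Otherwise some attack, say on $z$, lasts forever. If it makes $h_e(z)+2$ steps, then $a_e(z,-)$ takes $h_e(z)+2$ distinct values, and so changes more than $h_e(z)$ times. If it makes fewer steps, then $a_e(z,s)\neq f_n(z)$ at almost every stage $s$ at which $\rho$ is visited.
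\end{proof}

\begin{Lemma} \label{lemma:eta}
Every requirement $\eta_{n,e_0,e_1}$ is met.
\end{Lemma}
\begin{proof}
Let $\eta$ be the node for this requirement on the true path, and suppose both sides equal the total function $H$. Then the true outcome is $\infty$. Call a stage \emph{expansionary} if $\eta$ has outcome $\infty$ at that stage. Call an expansionary stage \emph{safe} if no marker for $P_n$ that exists when $\eta$ is visited at that stage is ever enumerated. The set of safe stages is computable in $P_n$.

\medskip\noindent\emph{Claim 1: There are infinitely many safe stages.}
Let $\delta\succeq\eta^\frown\infty$ be a $\delta$-node on the true path. Let $t$ be the last stage at which $\delta$ acts, and let $s$ be the next expansionary stage. The node $\delta$ is not initialized after $t$, since it would then appoint a new follower. So nodes of higher priority than $\delta$ never act after $t$, and their markers are never enumerated.

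The nodes of lower priority than $\delta$ were initialized at stage $t$. If one of them has a marker when $\eta$ is visited at stage $s$, then it was visited at a stage strictly between $t$ and $s$, in order to arm an argument. So it lies to the right of $\eta^\frown\infty$, and its marker is cancelled at stage $s$. Thus $s$ is safe. Since $t\geq|\delta|$ and $\delta$ can be arbitrarily long, the claim follows.

\medskip
Given $m$, use $P_n$ to find a safe stage $s$ at which the length exceeds $m$. Let $v$ be the common value of the two sides at $m$ at this stage. The next claim shows that $v=H(m)$, so that $H\leqt P_n$.

\medskip\noindent\emph{Claim 2: At each expansionary stage $s'\geq s$, both sides have value $v$ at $m$ when $\eta$ is visited, and one of these two computations survives until the next expansionary stage.}
We use induction on $s'$. The first assertion holds at $s$. At later expansionary stages it follows from the second assertion for the previous one, since the sides agree at $m$.

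For the second assertion, nodes of higher priority than $\eta$ do not act. Nodes to the right of $\eta^\frown\infty$ are initialized at stage $s'$, so the numbers they enumerate later exceed both uses. Nodes extending $\eta^\frown\infty$ enumerate only at expansionary stages. So the only threat is the single number that may be enumerated at stage $s'$ itself. Unless this number is a marker entering $P_n$, it injures at most one side.

Suppose it is a marker $p$ for $P_n$, belonging to the node $\rho$. Since $s$ is safe, $p$ was chosen after the visit to $\eta$ at stage $s$. It was also chosen before the visit to $\eta$ at stage $s'$. By the induction hypothesis, just after $p$ was chosen, one side had a convergent computation at $m$. Its use is less than $p$, because $p$ was chosen large.

This computation is not injured between the choice of $p$ and the enumeration of $p$. Indeed, $\rho$ acted when it chose $p$, so nodes of lower priority than $\rho$ afterwards enumerate only numbers above the use. The node $\rho$ itself enumerates nothing in this period, and an action by a node of higher priority would have cancelled $p$. So the computation is still present at stage $s'$, and $p$ does not injure it.
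\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:join}]
We have seen that $D_0$ and $D_1$ are noncomputable. Parts (1) and (2) are Lemmas~\ref{lemma:eta} and~\ref{lemma:tau}.

For (3), suppose $X_n\nleqt Y_n$. By Lemma~\ref{lemma:rho}, no $\rho$-node for $n$ on the true path has true outcome $\infty$. So none of them is idle, and by the same lemma no pair $\langle a_e,h_e\rangle$ approximates $f_n$. By Lemma~\ref{lemma:f}, $X_n\oplus P_n$ computes a function that is not $\omega$-c.a.

For (4), if $X_n=\emptyset$ then no attack for $n$ is ever opened.
\end{proof}

\section{Indexing the R.E.\ Degrees} \label{sec:index}
Take $\langle L_b\rangle$ from Lemma~\ref{lemma:split} and $\langle G_j\rangle$ from Lemma~\ref{lemma:witness}. Apply Theorem~\ref{thm:join} to
\[X_{\langle a,j\rangle}=W_a,\qquad Y_{\langle a,j\rangle}=G_j.\]
Let $\bm{l}_b$, $\bm{g}_j$, $\bm{p}_n$ and $\bm{d}_i$ be the degrees of $L_b$, $G_j$, $P_n$ and $D_i$. The next lemma recovers every \re degree from the two cones above $\bm{d}_0$ and $\bm{d}_1$.

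\begin{Lemma} \label{lemma:recover}
For all $n,j,b,e\in\omega$ and all $\bm{x}\in\Rt$:
\begin{enumerate}
\item $\bm{p}_n=(\bm{p}_n\cup\bm{d}_0)\cap(\bm{p}_n\cup\bm{d}_1)$;
\item $\bm{x}\leq\bm{g}_j$ if and only if, for every $a$, the degree $\bm{x}\cup\bm{p}_{\langle a,j\rangle}$ bounds no critical triple;
\item $\bm{x}\leq\bm{l}_b$ if and only if $G_i\leqt L_b$ for every $i$ with $\bm{g}_i\leq\bm{x}$;
\item $\bm{w}_e=\bm{l}_{2e}\cup\bm{l}_{2e+1}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (1) is Theorem~\ref{thm:join}(1).

For (2), suppose $\bm{x}\leq\bm{g}_j$. Then $\bm{x}\cup\bm{p}_{\langle a,j\rangle}$ is $\leq\omega$-fickle for every $a$, by Theorem~\ref{thm:join}(2). If instead $\bm{x}=\bm{w}_a\nleq\bm{g}_j$, then $\bm{x}\cup\bm{p}_{\langle a,j\rangle}$ is $>\omega$-fickle, by Theorem~\ref{thm:join}(3). Now apply Theorem~\ref{thm:dgw}.

Part (3) follows from Lemma~\ref{lemma:witness}, and part (4) is Lemma~\ref{lemma:split}.
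\end{proof}

In particular, an automorphism that fixes both cones pointwise fixes in turn each $\bm{p}_n$, each $\bm{g}_j$, each $\bm{l}_b$ and each $\bm{w}_e$. So $[\bm{d}_0,\bm{0}']\cup[\bm{d}_1,\bm{0}']$ is an automorphism base. Nies's theorem turns this argument into a definition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bm{d}=\bm{d}_0\cup\bm{d}_1$. Choose $n$ with $X_n=\emptyset$. Then $\bm{p}_n=\bm{0}$ by Theorem~\ref{thm:join}(4), so $\bm{d}_0\cap\bm{d}_1=\bm{0}$. By the non-diamond theorem $\bm{d}<\bm{0}'$, and by density $[\bm{d},\bm{0}']$ is infinite. Let $\hat0,\hat1,\ldots$ be the sequence
\[\bm{w}_0\cup\bm{d},\quad\bm{w}_1\cup\bm{d},\quad\ldots\]
with repetitions deleted. The relation ``$\bm{w}_e=\hat n$'' between $e$ and $n$ is arithmetical.

The set $N=\{\hat n:n\in\omega\}$ and the graphs of addition and multiplication on $N$ are therefore arithmetical relations on $[\bm{d},\bm{0}']$. For $i<2$, the set
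\[S_i=\{(\hat n,\ \bm{p}_n\cup\bm{d}_i):n\in\omega\}\]
is an arithmetical relation on $[\bm{d}_i,\bm{0}']$. The degrees $\bm{d}$, $\bm{d}_0$ and $\bm{d}_1$ are nonzero, so by Theorem~\ref{thm:nies} these five relations are definable with parameters. Let $\bar{\bm{q}}$ list the parameters. In the rest of the proof, ``definable'' means definable from $\bar{\bm{q}}$.

Since $N$ with its operations is a definable copy of $\langle\omega,+,\times\rangle$, the copy on $N$ of any arithmetical relation on $\omega$ is definable. We now apply the four parts of Lemma~\ref{lemma:recover} in order.
\begin{enumerate}
\item The map $\hat n\mapsto\bm{p}_n$ is definable, since $\bm{p}_n$ is the meet of the images of $\hat n$ under $S_0$ and $S_1$.
\item The map $\hat\jmath\mapsto\bm{g}_j$ is definable, since $\bm{g}_j$ is the greatest $\bm{x}$ such that no $\bm{x}\cup\bm{p}_{\langle a,j\rangle}$ bounds a critical triple. The quantifier over $a$ is a quantifier over $N$.
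\item The map $\hat b\mapsto\bm{l}_b$ is definable, since $\bm{l}_b$ is the greatest $\bm{x}$ such that $\bm{g}_i\leq\bm{x}$ implies $G_i\leqt L_b$ for all $i$. The condition $G_i\leqt L_b$ is arithmetical in $i$ and $b$, so it can be evaluated in $N$.
\item The map $\hat e\mapsto\bm{w}_e=\bm{l}_{2e}\cup\bm{l}_{2e+1}$ is definable. \qedhere
\end{enumerate}
\end{proof}

Fix the formulas given by Theorem~\ref{thm:main}, together with formulas for zero and successor on $N$. For any tuple $\bar{\bm{r}}$ of the same length as $\bar{\bm{q}}$, let $N_{\bar{\bm{r}}}$ be the structure that these formulas define from $\bar{\bm{r}}$. Let $F_{\bar{\bm{r}}}$ be the relation defined from $\bar{\bm{r}}$ by the formula for $\hat e\mapsto\bm{w}_e$. These objects are arithmetical, with a bound on their complexity that does not depend on $\bar{\bm{r}}$.

\begin{proof}[Proof of Corollary~\ref{cor:param}]
(1) Relations definable with parameters are arithmetical, because $\leqt$ is arithmetical on indices. Conversely, let $U(i,e_1,\ldots,e_r)$ be a universal $\Sigma^0_k$ relation. Consider the formula in $\bm{x}_1,\ldots,\bm{x}_r$, with parameters $\bar{\bm{q}}$ and $\hat\imath$, which says that there are $\hat e_1,\ldots,\hat e_r\in N$ with $\bm{x}_l=F_{\bar{\bm{q}}}(\hat e_l)$ for each $l$ and such that $U(i,e_1,\ldots,e_r)$ holds in $N$. As $i$ varies, it defines every $r$-ary $\Sigma^0_k$ relation.

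(2) Let $\pi$ be an automorphism, and let $\bar{\bm{r}}=\pi(\bar{\bm{q}})$. Then $\pi(\hat e)$ is the $e$-th element of $N_{\bar{\bm{r}}}$, and $F_{\bar{\bm{r}}}$ sends it to $\pi(\bm{w}_e)$. So $\pi$ is determined by $\bar{\bm{r}}$. Hence $\bar{\bm{q}}$ is an automorphism base, and there are at most countably many automorphisms.

Moreover, $\bm{w}_i=\pi(\bm{w}_e)$ holds if and only if there are indices $i_0,\ldots,i_e$ such that $\bm{w}_{i_0}$ is the zero of $N_{\bar{\bm{r}}}$, each $\bm{w}_{i_{l+1}}$ is the successor of $\bm{w}_{i_l}$, and $F_{\bar{\bm{r}}}(\bm{w}_{i_e})=\bm{w}_i$. This condition is arithmetical in $e$ and $i$.
\end{proof}

\section{Definability without Parameters} \label{sec:free}
To remove the parameters as far as possible, we show that the tuples that behave like $\bar{\bm{q}}$ can be recognized inside $\Rt$.

\begin{Lemma} \label{lemma:orbit}
The orbit of $\bar{\bm{q}}$ under the automorphisms of $\Rt$ is definable without parameters.
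\end{Lemma}
\begin{proof}
Suppose $N_{\bar{\bm{r}}}$ is a model of Robinson arithmetic. Its standard part consists of the degrees that can be reached from its zero by a finite chain of successors. So there is a $k$, independent of $\bar{\bm{r}}$, such that the standard part is a $\Sigma^0_k$ subset of $\Rt$. By Corollary~\ref{cor:param}(1), fix a formula $\chi$ that defines every $\Sigma^0_k$ subset of $\Rt$ as its parameters vary. Also fix indices $e_l$ such that the $l$-th entry of $\bar{\bm{q}}$ is $\bm{w}_{e_l}$. Let $\Theta(\bar{\bm{r}})$ be the first-order formula saying:
\begin{enumerate}
\item $N_{\bar{\bm{r}}}$ is a model of Robinson arithmetic, and $F_{\bar{\bm{r}}}$ is a function from $N_{\bar{\bm{r}}}$ onto $\Rt$;
\item for every choice of parameters, if the set defined by $\chi$ contains the zero of $N_{\bar{\bm{r}}}$ and contains the successor of each of its members in $N_{\bar{\bm{r}}}$, then it includes $N_{\bar{\bm{r}}}$;
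\item for all $x,y\in N_{\bar{\bm{r}}}$, we have $F_{\bar{\bm{r}}}(x)\leq F_{\bar{\bm{r}}}(y)$ if and only if $N_{\bar{\bm{r}}}$ satisfies ``$W_x\leqt W_y$'';
\item for each $l$, $F_{\bar{\bm{r}}}$ sends the numeral $e_l$ to the $l$-th entry of $\bar{\bm{r}}$.
\end{enumerate}
The tuple $\bar{\bm{q}}$ satisfies $\Theta$, and so does every tuple in its orbit.

Conversely, suppose $\Theta(\bar{\bm{r}})$ holds. Applying (2) to the standard part shows that $N_{\bar{\bm{r}}}$ is a copy of $\langle\omega,+,\times\rangle$. Send $\bm{w}_e$ to the image under $F_{\bar{\bm{r}}}$ of the $e$-th element of $N_{\bar{\bm{r}}}$. By (1) and (3), this is a well-defined automorphism of $\Rt$. By (4), it sends $\bar{\bm{q}}$ to $\bar{\bm{r}}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
(1) Definable relations are arithmetical and invariant. Conversely, an arithmetical relation $S$ is defined by some formula $\varphi(\bar{\bm{x}},\bar{\bm{q}})$, by Theorem~\ref{thm:main}. If $S$ is invariant, then $\varphi(\bar{\bm{x}},\bar{\bm{r}})$ defines $S$ for every $\bar{\bm{r}}$ in the orbit of $\bar{\bm{q}}$. So $S$ is defined by
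\[(\exists\bar{\bm{r}})\,[\Theta(\bar{\bm{r}})\wedge\varphi(\bar{\bm{x}},\bar{\bm{r}})].\]

(2) Every tuple of degrees is the unique solution of some formula $\varphi(\bar{\bm{x}},\bar{\bm{q}})$, and the displayed formula then defines its orbit. So every type realized in $\Rt$ is isolated. Thus $\Rt$ is a countable atomic model, and is therefore prime. An elementary substructure contains some $\bar{\bm{r}}$ satisfying $\Theta$. Every degree is definable from $\bar{\bm{r}}$, so the substructure is all of $\Rt$.

(3) If $\Rt$ is rigid, then every relation is invariant, and (1) applies. Conversely, singletons are arithmetical. If they are all definable, then every automorphism fixes every degree.
\end{proof}

For each $\alpha\leq\epsilon_0$, the class of $\leq\alpha$-fickle \re degrees is defined by quantifying over indices of reductions and of approximations along a fixed canonical well-ordering \citep{dg}. The class is therefore arithmetical, and we get:

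\begin{Corollary} \label{cor:levels}
For every $\alpha\leq\epsilon_0$, the $\leq\alpha$-fickle degrees are definable in $\Rt$ from $\bar{\bm{q}}$. They are definable without parameters if and only if they are invariant under the automorphisms of $\Rt$.
\end{Corollary}

\section{Future Work} \label{sec:future}
By Corollary~\ref{cor:free}, what remains of the biinterpretability conjecture is exactly the rigidity of $\Rt$. By Lemma~\ref{lemma:orbit} and Corollary~\ref{cor:param}, the automorphisms correspond one-to-one with the solutions of $\Theta$. So rigidity is expressed by a single first-order sentence about $\Rt$.

\begin{Question}
Is $\bar{\bm{q}}$ the only tuple that satisfies $\Theta$?
\end{Question}

Our definitions use coding, and do not produce lattices of the kind sought by \citet{ko}. They do reduce the definability of each level of the fickleness hierarchy to an invariance problem.

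\begin{Question}
Does every automorphism of $\Rt$ preserve the $\leq\alpha$-fickle degrees when $\omega^\omega\leq\alpha\leq\epsilon_0$?
\end{Question}

Finally, our proof uses two specially constructed cones.

\begin{Question}
Is $[\bm{d},\bm{0}']$ an automorphism base for $\Rt$ for every \re degree $\bm{d}<\bm{0}'$?
\end{Question}

\begin{thebibliography}{99}

\bibitem[Cholak et~al.(2001)]{cgs}
Cholak, P., Groszek, M., Slaman, T.A., 2001. An almost deep degree. J. Symbolic Logic 66, 881--901.

\bibitem[Downey and Greenberg(2020)]{dg}
Downey, R., Greenberg, N., 2020. A Hierarchy of Turing Degrees. Annals of Mathematics Studies 206, Princeton University Press.

\bibitem[Downey et~al.(2007)]{dgw}
Downey, R., Greenberg, N., Weber, R., 2007. Totally $\omega$-computably enumerable degrees and bounding critical triples. J. Math. Log. 7, 145--171.

\bibitem[Jockusch et~al.(2004)]{jly}
Jockusch, Jr., C.G., Li, A., Yang, Y., 2004. A join theorem for the computably enumerable degrees. Trans. Amer. Math. Soc. 356, 2557--2568.

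\bibitem[Ko(2021)]{ko}
Ko, L., 2021. Towards characterizing the $>\omega^2$-fickle recursively enumerable Turing degrees. arXiv:2109.09215.

\bibitem[Lachlan(1966)]{lachlan}
Lachlan, A.H., 1966. Lower bounds for pairs of recursively enumerable degrees. Proc. London Math. Soc. (3) 16, 537--569.

\bibitem[Lempp and Slaman(1989)]{ls}
Lempp, S., Slaman, T.A., 1989. A limit on relative genericity in the recursively enumerable sets. J. Symbolic Logic 54, 376--395.

\bibitem[Nies(2003)]{nies}
Nies, A., 2003. Parameter definability in the recursively enumerable degrees. J. Math. Log. 3, 37--65.

\bibitem[Nies et~al.(1998)]{nss}
Nies, A., Shore, R.A., Slaman, T.A., 1998. Interpretability and definability in the recursively enumerable degrees. Proc. London Math. Soc. (3) 77, 241--291.

\bibitem[OpenAI(2026)]{openai}
OpenAI, 2026. Rigidity of the Turing degrees. Preprint, September 24, 2026, \url{https://github.com/openai/math}.

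\bibitem[Robinson(1971)]{robinson}
Robinson, R.W., 1971. Interpolation and embedding in the recursively enumerable degrees. Ann. of Math. (2) 93, 285--314.

\bibitem[Sacks(1963)]{sacks63}
Sacks, G.E., 1963. On the degrees less than $\bm{0}'$. Ann. of Math. (2) 77, 211--231.

\bibitem[Sacks(1964)]{sacks64}
Sacks, G.E., 1964. The recursively enumerable degrees are dense. Ann. of Math. (2) 80, 300--312.

\bibitem[Slaman and Soskova(2018)]{ss}
Slaman, T.A., Soskova, M.I., 2018. The $\Delta^0_2$ Turing degrees: automorphisms and definability. Trans. Amer. Math. Soc. 370, 1351--1375.

\bibitem[Slaman and Woodin(2005)]{sw}
Slaman, T.A., Woodin, W.H., 2005. Definability in degree structures. Manuscript.

\bibitem[Soare(1987)]{soare}
Soare, R.I., 1987. Recursively Enumerable Sets and Degrees. Springer, Berlin.

\end{thebibliography}

\end{document}
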